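\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand{\Z}{{\bf Z}}\newcommand{\Q}{{\bf Q}}\newcommand{\R}{{\bf R}}
\newcommand{\Hn}{{\bf H}^n}\newcommand{\G}{{\bf G}}
\newcommand{\N}{\mathcal N}\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}\newcommand{\T}{\mathcal T}

\title{Flat manifolds stably bound geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the product of any closed flat manifold with a circle is the cusp cross-section of a one--cusped hyperbolic manifold. The question of Farrell and Zdravkovska therefore has a positive answer after one stabilisation.
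\end{abstract}

\section{Introduction}

Hamrick and Royster \cite{HR} proved that every closed flat manifold is the boundary of a compact manifold. Farrell and Zdravkovska \cite{FZ} asked whether the interior of that compact manifold can be taken to be hyperbolic of finite volume.

We say that a closed connected flat manifold {\em bounds geometrically} if it is diffeomorphic to the cusp cross-section of a complete finite volume hyperbolic manifold $W$ with exactly one cusp. It does so {\em orientably} if $W$ can be chosen orientable.

Long and Reid \cite{LR} showed that a flat $3$--manifold which bounds orientably has integral $\eta$--invariant, and this excludes two of the six orientable ones. Positive results are scarce. Kolpakov and Martelli \cite{KM} realised the $3$--torus, and Kolpakov and Slavich \cite{KS} the half-turn manifold. The existence of any one--cusped hyperbolic $n$--manifold with $n\ge5$ is recorded as open in \cite{R}, and by a theorem of Stover \cite{S} none is arithmetic if $n\ge30$. Every flat manifold does occur if further cusps are permitted \cite{N,LR2,Mc} (see also \cite{CR}), or if the negative curvature is allowed to vary \cite{On} (see \cite{H} for the almost flat case).

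Our main result places no restriction on the dimension or the holonomy of the fibre $F$, which is always connected and of positive dimension.

\begin{theorem}\label{main}
Let $F$ be a closed flat manifold and $\alpha$ an isometry of $F$ of odd order. Then the mapping torus $F_\alpha$ bounds geometrically.
\end{theorem}

The case where $\alpha$ is the identity gives:

\begin{corollary}\label{stable}
For every closed flat manifold $F$, the product $F\times S^1$ bounds geometrically.
\end{corollary}

In view of \cite{LR}, an orientable version needs a further hypothesis.

\begin{theorem}\label{orient}
Suppose in addition that $F$ is orientable and has an orientation reversing isometric involution $\iota$ commuting with $\alpha$. Then $F_\alpha$ bounds orientably.
\end{theorem}

\begin{corollary}\label{groups}
For every closed orientable flat manifold $F$, the product $F\times T^2$ bounds orientably. Tori of all dimensions bound orientably, and every finite group is the holonomy group of the cusp of an orientable one--cusped hyperbolic manifold.
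\end{corollary}

For one large class no stabilisation is needed:

\begin{corollary}\label{odd}
A closed flat manifold with holonomy of odd order and positive first Betti number bounds geometrically.
\end{corollary}

This class contains the third-turn $3$--manifold, so orientability of $W$ is essential to the obstruction of \cite{LR}. We do not decide whether every flat manifold itself bounds geometrically.

Like the manifolds of Gromov and Piatetski-Shapiro \cite{GPS}, ours are glued from arithmetic pieces, but the cuts are not totally geodesic. We construct a neighbourhood of a cusp, called a frame, which has the symmetry of the desired flat manifold and whose boundary carries no parabolic elements. We find an arithmetic manifold in which all cusps have disjoint frames. We then remove these, and fill all the holes in a cover of what remains with a single one--cusped cover of the frame.

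\section{Proofs}

We first fix notation and state the results that we use. Put $d=\dim F+1$ and $n=d+1$, and let $a$ be the order of $\alpha$. For Theorem \ref{main} take $\iota$ to be the identity. On $F\times\R$, with $t$ the second coordinate, the maps
$$\alpha\times{\rm id},\qquad s_1=\iota\times(t\mapsto-t),\qquad s_2=\iota\times(t\mapsto1-t)$$
generate a group $E\cong\Z/a\times D_\infty$. For every $j>0$ the quotient of $F\times\R$ by $\alpha(s_2s_1)^j$ is $F_\alpha$. Let $\Pi$ be the group of lifts of elements of $E$ to $\R^d$, so that $\Pi/\pi=E$, where $\pi=\pi_1F$.

After an affine change of coordinates, $\Pi<\Q^d\rtimes\Phi$, where the group $\Phi<{\rm GL}_d(\Z)$ of linear parts preserves a positive definite integral form $q_F+t^2$. Add an integral hyperbolic plane to this form and let $\G$ be the group of rational isometries of the resulting $\Hn$. In the upper half-space over $\R^d$, the group $\G$ contains $\Phi$ and the rational translations and dilations. It is transitive on the rational points at infinity. An {\em arithmetic} group will mean a subgroup of $\G$ commensurable with the group $\G_\Z$ of integral isometries.

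\begin{theorem}\label{arith}
Let $\Gamma$ be arithmetic.

{\rm(a) \cite{BHW}} A geometrically finite subgroup of $\Gamma$ is separable, and has a finite index subgroup which is a retract of a finite index subgroup of $\Gamma$.

{\rm(b) \cite{MPS}} Let $\Gamma$ be torsion-free, and let $H_1,H_2$ be geometrically finite subgroups with no common parabolic fixed point. They have finite index subgroups $H_1',H_2'$ containing $H_1\cap H_2$ such that $\langle H_1',H_2'\rangle$ is geometrically finite and equals $H_1'*_{H_1\cap H_2}H_2'$.
\end{theorem}

\begin{theorem}\label{special}
Let $G$ be a hyperbolic group.

{\rm(a) \cite{BW,A,HW}} If any two points of $\partial G$ are separated by the limit set of a quasiconvex codimension one subgroup, then $G$ is virtually special, and its quasiconvex subgroups are separable.

{\rm(b) \cite{W,AGM2}} Let $G$ be virtually special and $\{P_i\}$ a finite almost malnormal family of quasiconvex subgroups. There are finite index subgroups $\dot P_i\lhd P_i$ such that, for any finite index $P_i'\lhd P_i$ contained in $\dot P_i$, some finite index normal subgroup of $G$ meets each $P_i$ exactly in $P_i'$.
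\end{theorem}

Part (b) is the usual consequence of Wise's malnormal special quotient theorem. Rational hyperplanes are dense, so part (a) applies to every convex cocompact subgroup of an arithmetic group.

The next lemma is the argument of the appendix to \cite{A}, with the cusps left unfilled.

\begin{lemma}\label{quot}
Let $\Gamma$ be arithmetic, $H<\Gamma$ convex cocompact, and $H'<H$ of finite index. There is a normal subgroup $\N$ of $\Gamma$, contained in the normal closure of $H'$, such that $H\cap\N$ has finite index in $H$, and $\Gamma_\xi\cap\N\Gamma_\zeta$ is finite whenever $\xi,\zeta$ are rational points with $\xi\notin\N\zeta$.
\end{lemma}

\begin{proof}
The {\em height} of $H$ is the largest number of distinct cosets $gH$ for which the groups $gHg^{-1}$ have infinite intersection. The {\em relative height} counts only non-parabolic intersections.

We use the following facts. Let $(G,\mathcal P)$ be relatively hyperbolic and $H$ relatively quasiconvex, with each $H\cap gPg^{-1}$ finite or of finite index in $gPg^{-1}$. Consider quotients of $G$ by subgroups $N_P\lhd P$ such that $gN_Pg^{-1}<H$ whenever $H\cap gPg^{-1}$ is infinite. Suppose the filling is long, that is, the $N_P$ avoid a large enough finite set of nontrivial elements. Then:
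\begin{itemize}
\item the quotient is hyperbolic relative to the groups $P/N_P$, which inject \cite{O2};
\item the image of $H$ is relatively quasiconvex and is the quotient of $H$ by the groups $gN_Pg^{-1}$ just mentioned, and finitely many given cosets of $H$ stay distinct \cite[\S4]{AGM1}, \cite[\S4]{GM};
\item if every $P/N_P$ is finite, the height of the image of $H$ is at most the relative height of $H$ \cite[\S7]{GM}.
\end{itemize}

Now let the members of $\mathcal P$ be virtually abelian. Let $H$ be relatively quasiconvex and virtually special, and meet their conjugates in finite groups. By \cite{HrW}, $H$ has finite height $h$ and the infinite $h$--fold intersections fall into finitely many conjugacy classes. Suppose $h>0$. The commensurators of these intersections form an almost malnormal family $\mathcal P'$, which may be added to the peripheral structure \cite{O1}. The relative height of $H$ is then less than $h$.

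Fill $\mathcal P'$ along deep finite index subgroups lying in conjugates of $H'$, and do not fill $\mathcal P$. The quotient $G_1$ is hyperbolic relative to $\mathcal P$. The image $H_1$ of $H$ is relatively quasiconvex, and is virtually special by the malnormal special quotient theorem. In a further long filling of $\mathcal P$ with finite quotients, $H_1$ injects and has height less than $h$. The injectivity shows that $H_1$ meets conjugates of members of $\mathcal P$ in finite groups. Since any $h$ given cosets can be kept distinct, $H_1$ already has height less than $h$ in $G_1$.

Starting from $\Gamma$ and repeating, we reach a quotient $\Gamma/\N$ in which $H$ has finite image and the cusp groups inject as an almost malnormal family.
\end{proof}

\head{Chambers}
The {\em chambers} of a locally finite family of hyperplanes are the closures of its complementary components. A {\em vertex} of a chamber is a rational point in its closure at infinity. Two chambers are {\em linked} if their distance is less than $1$; in particular, chambers with a common vertex are linked. A set of chambers is {\em connected} if it is connected under linking.

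\begin{proposition}\label{chambers}
There are a finite index subgroup $\Gamma'$ of the level $3$ congruence subgroup, normalised by $\Phi$, a constant $c$, and a family of rational hyperplanes forming finitely many orbits of $\Gamma=\Gamma'\Phi$, with the following properties.
\begin{enumerate}
\item Hyperplanes of the family pass through every rational point in $d$ independent directions, and some of those through $\infty$ have the form $t={\rm const}$.
\item Distinct chambers with a common vertex are inequivalent under the group generated by the $\Gamma'$--stabilisers of chambers.
\item The union of a connected set of chambers is $c$--quasiconvex.
\item If a complete geodesic stays a bounded distance from each of two connected sets of chambers, then the union of the two sets is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose finitely many $\G_\Z$--orbits of integral spacelike vectors $v$ whose orthogonal hyperplanes satisfy (1). Choose a $\G_\Z$--invariant family of disjoint horoballs, each meeting only those hyperplanes that pass through its centre. Let $\Gamma^1$ be the congruence subgroup of a level divisible by $3$ and larger than every $2\langle v,v\rangle$. The vectors form $k_0$ orbits of $\Gamma^1$; put $k=k_0|\Phi|$. Within one orbit, either $\langle v,v'\rangle\ge\langle v,v\rangle$ or $\langle v,v'\rangle<-\langle v,v\rangle$. So the corresponding family $\mathcal B$ consists of disjoint co-oriented hyperplanes, and those through a common rational point are co-oriented coherently.

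Fix a large $R$, depending only on $k$. Call two members of $\mathcal B$ {\em close} if they meet a common $R$--ball which is not contained in one of the horoballs. There are finitely many orbits of close pairs. By separability there is a finite index $\Gamma^2\lhd\Gamma^1$ such that no close pair lies in one $\Gamma^2$--orbit. Number these orbits $1,\dots,s$.

Counting crossings with sign gives a function $\ell\colon\mathcal B\to\Z$ and a homomorphism $\chi$ with $\ell(\gamma P)=\ell(P)+\chi(\gamma)$. By coherence, $\chi$ is nonzero on the $\Gamma^2$--stabiliser of each rational point lying on $\mathcal B$. Let the integer $l$ exceed the difference of $\ell$ on every close pair. Take a prime $p>(s+1)l$ such that $\chi$ is nonzero modulo $p$ on each of these stabilisers. Keep a hyperplane $P$ of the $i$th orbit when $\ell(P)\equiv il\pmod p$. No close pair is kept, and every rational point on $\mathcal B$ is on a kept hyperplane.

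Our family is the union of the $\Phi$--translates of the kept families. Let $\Gamma'<\Gamma^1$ be a finite index subgroup, normalised by $\Phi$, which preserves each of these $k$ families. Property (1) holds. Signed crossing numbers with the $k$ families define a function from chambers to $\Z^k$. It is preserved by the $\Gamma'$--stabiliser of any chamber, and by coherence it distinguishes chambers with a common vertex. This gives (2). We also have:
\begin{quote}
$(*)$ An $R$--ball meets at most $2^k$ chambers, or else all the chambers it meets have a common vertex.
\end{quote}

For (3), consider a chain of consecutively linked chambers, and replace each by its closed $\frac12$--neighbourhood. Let $z$ be at distance $u>0$ from their union. Put $\delta=2\pi e^{-u}$ and $C=2^{k+1}+1$. Each member has visual diameter at most $\delta$ from $z$. We claim that the union has visual diameter at most $C\delta$.

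Take a counterexample with fewest members. Then only consecutive members are linked, and the visual diameter is at most $(C+1)\delta$. Call a member {\em big} if its distance from $z$ is less than $u+\log C$. The big members meet a common ball whose radius depends only on $C$, so by $(*)$ there are at most $2^k$ of them. The others form at most $2^k+1$ shorter chains, each of visual diameter at most $\delta$ by minimality. The total is at most $C\delta$, a contradiction. Applying the claim to a point $z$ on a geodesic joining the two ends gives (3), with $c=\log2C+\frac12$.

In (4), the geodesic lies within $c$ of both sets. Apply $(*)$ to a ball centred on it. In the second alternative we are done. In the first, a segment of length at least $(R-c)/2^{k+1}$ lies within $c$ of a single chamber from each set. For $R$ large both chambers pass within $\frac14$ of its midpoint, so they are linked.
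\end{proof}

The group $\Gamma'$ is torsion-free and orientation preserving, and its cusp groups consist of translations. Thus $\Gamma_\infty=\Lambda\rtimes\Phi$ for a lattice $\Lambda<\Q^d$. By (1), stabilisers of chambers are convex cocompact.

\head{Shells and frames}
Choose orientation preserving $g_1,\dots,g_h\in\G$ taking $\infty$ to representatives of the cusps of $\Gamma'$. After composing with dilations, the stabiliser of $\infty$ in $g_j^{-1}\Gamma'g_j$ lies in $\Lambda$.

By Klein combination, finitely many convex cocompact subgroups of $\Gamma'$ have conjugates which generate a convex cocompact group. Let $H$ be obtained in this way from the $\Gamma'$--stabilisers of representatives of the chambers. The set $\bigcup_j\Gamma'g_j\Gamma$ is a finite union of cosets $\Gamma'g$. Combine the groups $gHg^{-1}\cap\Gamma'$ in the same way and apply Lemma \ref{quot} in $\Gamma'$. This gives $\M\lhd\Gamma'$ containing a finite index subgroup of each $gHg^{-1}$, and we may take $\M$ inside every $g_j\Gamma g_j^{-1}$. Now apply the lemma to $H<\Gamma$, with $H'$ so small that every $gH'g^{-1}$ lies in $\M$. We obtain $\N\lhd\Gamma$ with
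\begin{equation}\label{nest}
g_j\N g_j^{-1}<\M<\Gamma'\cap g_j\Gamma g_j^{-1}\quad\hbox{for all }j.
\end{equation}
The group $\N$ lies in $\Gamma'$ and contains a finite index subgroup of every chamber stabiliser.

A {\em tile} is a chamber with vertex $\infty$. The vertical projections of the tiles form a periodic tiling of $\R^d$ by bounded cells, and Euclidean statements about tiles refer to these cells. By \ref{chambers}(2), distinct tiles are not $\N$--equivalent.

For a nonempty set $\T$ of tiles, let $\C(\T)$ be the connected component of $\N\T$ containing $\T$, and let $N(\T)$ be its stabiliser in $\N$. Then $\C(\T)=N(\T)\T$. We call the points of $N(\T)\infty$ the {\em tips}. The chambers of $\C(\T)$ at a tip $\nu\infty$ are exactly those of $\nu\T$, and there are none at the other points of $\N\infty$. Write $\C_0$ and $N_0$ when $\T$ consists of all tiles.

The pairs consisting of a chamber of $\C_0$ and one of its vertices form finitely many orbits of $\Gamma_\infty N_0$. If $\xi\notin\N\infty$, then $\xi$ has finite stabiliser in this group, by Lemma \ref{quot}. So the chambers of $\C_0$ at $\xi$ fill a spike of uniformly bounded width. It also follows that there are finitely many orbits of linked pairs in $\C_0$ without a common tip. Shrink the horoballs so that linked chambers of $\C_0$ remain at distance less than $1$ when the open horoballs centred outside $\N\infty$ are removed.

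The {\em body} of $\C(\T)$ is the union of its chambers with these horoballs removed. Its open $\frac12$--neighbourhood is connected. It is quasiconvex, because cutting off spikes of bounded width preserves quasiconvexity. Suppose $\Delta<\Gamma_\infty$ preserves $\T$ with finitely many orbits. Then $\Delta N(\T)$ acts on the body, cocompactly away from the tips. Hence it is geometrically finite, its only parabolic points are tips, and its stabiliser of $\infty$ is $\Delta$. Let
$$r\colon\Delta N(\T)\to\Delta$$
be the retraction with kernel $N(\T)$.

\begin{lemma}\label{sides}
There is a constant $w$, independent of $\T$, with the following property. Every component $U$ of the complement of the body is quasiconvex, and any two tiles outside $\T$ which meet $U$ are joined by a sequence of such tiles with Euclidean gaps at most $w$.
\end{lemma}

\begin{proof}
Up to its frontier, $U$ is a union of chambers outside $\C(\T)$ and removed horoballs. A path in $U$ gives a sequence of such chambers in which consecutive ones meet, or share a vertex other than $\infty$. So $U$ is quasiconvex by \ref{chambers}(3). Chambers which are not tiles lie below some fixed height $h_0$. By \ref{chambers}(3) again, a connected set of them has horizontal diameter at most $w=2h_0e^c$.
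\end{proof}

Put $K_0=\Lambda N_0$. A {\em shell} is a coset $X=xK_0$ with $x\in\bigcup_j\Gamma'g_j$. Its chambers, body and tips are those of $x\C_0$. By (\ref{nest}) and the choice of the $g_j$, every rational point is a tip of exactly one shell. On the stabiliser $\Gamma'_X$ define $r_X(\gamma)=r(x^{-1}\gamma x)\in\Lambda$.

\begin{lemma}\label{coord}
Let $X\ne X'$ be shells. There is a homomorphism from a finite index subgroup of $\Gamma'$ to $\Lambda$ which, where defined, equals $r_X$ on $\Gamma'_X$ and vanishes on $\Gamma'_{X'}$. Moreover $r_X$ vanishes on $\Gamma'_X\cap\Gamma'_{X'}$.
\end{lemma}

\begin{proof}
Write $X=xK_0$ and $X'=x'K_0$, and suppose $\gamma\in\Gamma'_X\cap\Gamma'_{X'}$ has $r_X(\gamma)\ne0$. By (\ref{nest}), the group $\Gamma'_{x\infty}\cap\M\Gamma'_{x'\infty}$ is infinite. Hence $x'\infty\in\M x\infty$, so $x'\in\M x\Lambda$, and $y=x^{-1}x'$ lies in $\Gamma$. Now $\Gamma_\infty\cap\N\Gamma_{y\infty}$ is infinite, so $y\in\N\Gamma_\infty$. Thus $\C_0$ and $y\C_0$ are components of the same set of chambers, and $x^{-1}\gamma x$ preserves both. If this element is parabolic they share a tip, and if it is loxodromic they coincide by \ref{chambers}(4). In either case $X=X'$. This proves the last assertion.

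Consequently $r_X$ and $0$ define a homomorphism on the amalgam given by \ref{arith}(b). Compose it with a virtual retraction from \ref{arith}(a), and note that homomorphisms to $\Lambda$ which agree on a finite index subgroup are equal.
\end{proof}

Choose nonzero linear forms $\lambda_1,\dots,\lambda_e\colon\Lambda\to\Z$ which span the dual space, are permuted up to sign by $\Phi$, and include a multiple of $t$. Let $\T_m$ be the set of tiles containing a point at which some $\lambda_i$ is within $\rho$ of $m\Z$. Here $\rho$ is fixed so large that the slabs $|\lambda_i|\le\rho$ have width greater than $w$. We also require that one of them contain a slab $\mathcal S$ of width greater than $w$, bounded by two hyperplanes $t={\rm const}$ of our family. The set $\T_m$ is a thickened grid, invariant under $m\Lambda\rtimes\Phi$, and $\T_m\subset\T_p$ when $p$ divides $m$. Put $N_m=N(\T_m)$.

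The convex hull of the limit set of $K_0$ enters the removed horoballs to bounded depth. So there is a constant $D\ge1$, independent of $\T$, such that the axis of a loxodromic preserving $\C(\T)$ lies within $D/2$ of its body. Choose a horoball $B$ at $\infty$, at depth at least $1$ in the given one, such that for each shell $xK_0$ the horoball $xB$ is at distance more than $D$ from the bodies of all other shells. This is possible because bodies are cocompact away from their own tips.

The {\em frame} $C_m$ is the union of the body of $\C(\T_m)$ and the horoballs $N_mB$. Its translates by $\G$ are also called frames.

\head{Disjoint frames}
A shell contains a family of frames for each position of the grid. We now choose these positions so that frames in different shells do not meet. The method is that of a hat guessing game.

\begin{proposition}\label{place}
For some $m$ there are a finite index subgroup $\Gamma_2<\Gamma'$ and a $\Gamma_2$--invariant family of frames $yC_m$, with $y\in\G$ orientation preserving, such that:
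\begin{enumerate}
\item every rational point is a tip of exactly one frame;
\item distinct frames are at distance at least $1$, and no loxodromic in $\Gamma_2$ preserves two of them;
\item the stabiliser of $yC_m$ in $\Gamma_2$ has finite index in $y(m\Lambda)N_my^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
An {\em offset modulo $m$} for a shell $xK_0$ is a coset $xu(m\Lambda)N_0$ with $u\in\Lambda$. It selects the frames $xu\nu C_m$, $\nu\in N_0$. Their chambers make up $xN_0(\T_m+u)$, and each tip of the shell belongs to one of them. These frames satisfy (2) among themselves, by \ref{chambers}(4).

Call two distinct shells {\em neighbours} if their bodies come within distance $D$. It suffices to choose offsets invariantly so that the selected frames of neighbours are more than $D$ apart.

There are finitely many $\Gamma'$--orbits of pairs of neighbours $X=xK_0$, $X'=x'K_0$. For such a pair, the part of the body of $X$ within $D$ of the body of $X'$ is compact modulo $\Gamma'_X\cap\Gamma'_{X'}$. By Lemma \ref{coord} this group lies in $xN_0x^{-1}$. So that part meets $xN_0\tau$ for only finitely many tiles $\tau$. Hence there is an integer $b$, independent of $p$, with the following property. Put
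$$Z_p=\{u\in\Lambda:\hbox{some }\lambda_i(u)\hbox{ is within }b\hbox{ of }p\Z\}.$$
If $u\notin Z_p$, then the frames selected by $xu$, modulo any multiple of $p$, are more than $D$ from $X'$. The same holds with the shells exchanged.

By Lemma \ref{coord} there is a finite index $\Gamma_1\lhd\Gamma'$ such that each pair of neighbours has homomorphisms $\phi,\psi\colon\Gamma_1\to\Lambda$ with
$$(\phi,\psi)=(r_X,0)\hbox{ on }\Gamma_1\cap\Gamma'_X,\qquad(\phi,\psi)=(0,r_{X'})\hbox{ on }\Gamma_1\cap\Gamma'_{X'}.$$
Consider one $\Gamma_1$--orbit of pairs $(\gamma X,\gamma X')$. Put $b_1=e(2b+1)$, and take large primes $p>b_1^2$ and $p'>p^d$. Choose $v\in\Lambda$ with every $\lambda_i(v)$ nonzero modulo $p'$, and an injection $f'$ of $\Lambda/p\Lambda$ into the multiples of $v$ in $\Lambda/p'\Lambda$.

Given $z'\in\Lambda/p'\Lambda$, at most $b_1$ classes $z\in\Lambda/p\Lambda$ satisfy $f'(z)-z'\in Z_{p'}$. The set $Z_p$ has density at most $b_1/p$. So we may choose $f(z')\in\Lambda/p\Lambda$ with $f(z')-z\notin Z_p$ for all these $z$. For $\gamma\in\Gamma_1$, give
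\begin{align*}
\gamma X&\quad\hbox{the offset}\quad\gamma x\,\bigl(f(\psi\gamma)-\phi\gamma\bigr)\quad\hbox{modulo }p,\\
\gamma X'&\quad\hbox{the offset}\quad\gamma x'\,\bigl(f'(\phi\gamma)-\psi\gamma\bigr)\quad\hbox{modulo }p'.
\end{align*}
Each offset depends only on its shell, by the properties of $\phi$ and $\psi$. For every $\gamma$, either the first bracket is outside $Z_p$ or the second is outside $Z_{p'}$.

Use different primes for different orbits of pairs, and let $m$ be the product of all of them. Take $\Gamma_2<\Gamma_1$ of finite index such that every $\phi$ and $\psi$ vanishes modulo $m$ on $\Gamma_2$, and every $r_X$ does so on $\Gamma_2\cap\Gamma'_X$. The latter is possible by separability. Choose the offsets not yet prescribed, modulo each prime, in any $\Gamma_2$--invariant way. The Chinese remainder theorem combines them into the required offsets modulo $m$.
\end{proof}

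We shall use the following observation twice. Suppose a locally finite family of closed subsets of $\Hn$ has disjoint connected open neighbourhoods. These neighbourhoods and the components of the complement of the family cover $\Hn$. The nerve of this cover is a graph, and it is a tree because $\Hn$ is simply connected. Consequently the edges at a member $C$ correspond to the components $U$ of $\Hn\setminus C$. In the neighbourhood of $C$, the set $U$ agrees with the component at the other end of the edge.

\begin{lemma}\label{outer}
Let $Y$ be a component of the complement of the frames of Proposition \ref{place}. Its stabiliser $\Gamma_Y<\Gamma_2$ is convex cocompact, and the stabilisers of the edges at $Y$ form a malnormal family of quasiconvex subgroups.
\end{lemma}

\begin{proof}
Let $U$ be a complementary component of $C_m$. By Lemma \ref{sides} it cannot cross the thickened grid, so at each tip it occupies a set of tiles of bounded width. Thus $U$ is quasiconvex even though the horoballs $N_mB$ have been taken out.

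A point outside $Y$, on a geodesic with ends in $Y$, lies outside the set $U$ belonging to some edge at $Y$. It is then close to the frontier of $U$, which lies in the closure of $Y$. So $Y$ is quasiconvex. It is also relatively compact modulo $\Gamma_Y$, since the frames contain a horoball at every rational point. Thus $\Gamma_Y$ is convex cocompact. The edge groups are its intersections with geometrically finite groups, so are quasiconvex. They are malnormal by \ref{place}(2).
\end{proof}

In particular, the stabilisers of the complementary components of $C_m$ in $K_m=(m\Lambda\rtimes\Phi)N_m$ are convex cocompact.

\head{Joining cusps}
Kolpakov and Martelli \cite{KM} reduce the number of cusps by changing gluings. We do this in a virtually free quotient, using the classical $3$--cycle argument.

\begin{lemma}\label{join}
Let $G$ act on a tree $T$ without inversions, with finite stabilisers and finite quotient. Suppose that $E<G$ is the stabiliser of a line $\ell$. For every $b$ there is a finite $G$--set, of size divisible by $b$, on which finite subgroups act freely and $E$ acts transitively, with a point stabiliser in $E$ generated by $\alpha(s_2s_1)^j$ for some $j>0$.
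\end{lemma}

\begin{proof}
A finite $G$--set $\Omega$ on which finite subgroups act freely gives a graph $G\backslash(T\times\Omega)$. Such sets exist since $G$ is virtually free. The components of $E\backslash(\ell\times\Omega)$ are immersed circles in this graph, which we call {\em loops}. They correspond to the $E$--orbits. Dividing $\ell\times\Omega$ by $\langle s_1,s_2\rangle$ instead gives a $\Z/a$--cover of the loops. We want a graph with a single loop, whose monodromy is $\alpha^{\pm1}$.

Fix an edge $\epsilon$ of $\ell$. A {\em gate} is an edge of the graph lying over $\epsilon$, together with a direction, which may agree with that of $\epsilon$ or not. Such an edge is a free $G_\epsilon$--orbit in $\Omega$. An isomorphism between gates of the same direction is an equivariant bijection of these orbits. Cutting gates at their midpoints and regluing by isomorphisms produces another graph of the same sort. A {\em pass} is a passage of a loop through a gate. Its {\em kind} consists of the direction of the gate and the $E$--orbit of the corresponding edge of $\ell$. Isomorphisms of gates act transitively on the passes of each kind, and even on their lifts to the $\Z/a$--cover.

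We first find a graph $Y$, of degree divisible by $b$, with a set of gates and an orientation of its loops such that:
\begin{itemize}
\item every pass follows the direction of its gate;
\item every loop has passes of every kind;
\item the graph $Z$, whose vertices are the gates and whose edges are the arcs between consecutive passes, is simple.
\end{itemize}
Start with a graph of very large girth and of degree divisible by $b$. Each loop traverses edges of each $E$--orbit many times in both directions, and each edge is traversed boundedly often. By the independent transversal lemma \cite[\S5.5]{AS}, we can select an edge for each loop, each $E$--orbit over $\epsilon$ and each direction of traversal, with all the selected edges far apart. Distinct translates of $\ell$ have bounded overlap. So the resulting graph $Z$ is $\pi_1$--injective on each component. The local choices of direction form a double cover of $Z$. By subgroup separability in free groups, there is a finite cover in which the preimage of $Z$ is simple and this double cover is trivial. A section gives the directions required.

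Take three copies of $Y$, and let $P$ be their set of passes. Suppose a graph contains a system of gates isomorphic to this one. We may reglue its gates by isomorphisms. We may also cut open the $i$th copy of $Y$ along its gates and splice it in. This reconnects the loops by the permutation $\theta_i$ which takes each pass of that copy to the next one, and it creates no other loops. Let $\mathcal G<\Z/a\wr{\rm Sym}(P)$ be the finite group generated by these moves. Each of its elements is realised by a sequence of moves, and $\mathcal G$ is transitive on $P$.

Take two consecutive gates in the first copy. Let $\sigma$ exchange the earlier with its twin in the second copy, and let $\tau$ exchange the later with its twin in the third. Since $Z$ is simple, the supports of $\theta_1\sigma\theta_1^{-1}$ and $\tau$ meet in one pass. So their commutator $\kappa$ is a $3$--cycle with one pass in each copy.

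The supports of the conjugates of $\kappa$ generate an invariant equivalence relation on $P$. The group $\mathcal G$ is generated by elements supported in at most two copies, and each of these preserves the class containing the support of $\kappa$. By transitivity that class is $P$. Hence $\mathcal G$ induces every even permutation of $P$. The commutator of $\kappa$ with an automorphism of a gate which rotates the lifts of one of its three passes is an element $(\alpha,\alpha^{-1},1,\dots,1)$. By conjugation, $\mathcal G$ contains such an element on any two passes.

Finally, take the three copies of $Y$ and reverse two gates of opposite directions. The new system of gates is isomorphic to the old, but some loop now has one pass with and one against the direction of its gate. Transposing two passes on different loops joins the loops. So some permutation of $P$ produces a single loop, and this loop still has two opposite passes. Transposing two opposite passes leaves a single loop, so the permutation can be taken even. Applying $(\alpha,\alpha^{-1})$ at two opposite passes changes the monodromy by $\alpha^{\pm2}$. As $a$ is odd, we can obtain any monodromy.
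\end{proof}

\begin{proposition}\label{inner}
After conjugation by a rational similarity, $\Pi$ lies in $m\Lambda\rtimes\Phi$ and the group $K=\Pi N_m$ has the following property. Let $U_j$ represent the $K$--orbits of complementary components of $C_m$, with stabilisers $A_j$, and let $\dot A_j<A_j$ have finite index. Then there are finite index subgroups $A_j'\lhd A_j$ inside $\dot A_j$ such that, for every $b$, there is a finite $K$--set $\Omega$ of size divisible by $b$ on which:
\begin{enumerate}
\item finite subgroups act freely;
\item $A_j$ acts through a free action of $A_j/A_j'$;
\item $\Pi$ acts transitively, with a point stabiliser $\pi_1F_\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall scale $\Pi$ by a large, highly divisible integer, and translate it so that the slab $\mathcal S$ lies about midway between the planes $t={\rm const}$ preserved by $s_1$ and $s_2$.

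{\em Layers.} Regard $\mathcal S$ as a set of tiles. A {\em layer} is a $K$--translate of the body of $\C(\mathcal S)$. Layers lie in $C_m$. If the scale is large, chambers of distinct layers are linked only when they share a tip, since the other linked pairs form finitely many orbits. So the layers have disjoint connected open neighbourhoods, chosen equivariantly, and give a tree $\widetilde T$ on which $K$ acts with finite quotient. Each $A_j$ fixes a vertex.

By Lemma \ref{sides}, the tiles above and below $\mathcal S$ lie in different complementary components $U^+$ and $U^-$ of its layer. Therefore the slabs $\Pi\mathcal S$ and the gaps between them form a line $\widetilde\ell$ in $\widetilde T$, which $\pi$ fixes pointwise.

Let $L$ be the stabiliser of the layer of $\mathcal S$, and $A<L$ the stabiliser of $U^-$. The set $U^-$ is quasiconvex and its $L$--translates are locally finite. It enters the horoball at a tip of the layer only as the upper or lower side there. Hence $A$ is geometrically finite, and each of its maximal parabolic subgroups is the full $L$--stabiliser of a tip.

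The convex hulls of the limit sets of $K$, $L$, $A$ and the $A_j$ belong to finitely many $K_m$--orbits, which do not depend on the scale. Each meets a small enough horoball at a tip in the whole horoball (for $K$), in a vertical slab, or not at all.

The tips are congruent to $\infty$ modulo $3$, so rational hyperplanes passing through no tip are dense. By compactness, finitely many $K_m$--orbits of these suffice to cross transversally every unit segment centred in the hull of $K$ outside $N_mB$. Choose a horoball $B'$, at depth at least $1$ in $B$, which misses these hyperplanes and is small enough for the previous paragraph. Now fix the scale, very large compared with the height of $B'$.

{\em Coning off.} The group $K^\circ=\langle\pi,s_2s_1\rangle N_m$ is torsion-free and normal of finite index in $K$. The manifold $\Hn/K^\circ$ has one cusp, with cross-section $F\times S^1$. We cone it off inside $B'$, following Mosher and Sageev \cite{MS} and Fujiwara and Manning \cite{FM}.

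The metric on the cone is $du^2+f(u)^2g$, with $g$ flat. Here $f$ is a fixed function equal to $\sinh u$ near $0$ and to $e^u/2$ for large $u$, with $f',f''>0$ for $u>0$. By the choice of scale, $g$ has injectivity radius greater than $4$, and the two slabs in the cusp are more than $4$ apart. The curvatures $-f''/f$ and $-(f'/f)^2$ have a negative upper bound, and a neighbourhood of the cone point is CAT$(-1)$ \cite[II.3.14]{BH}. So the universal cover $X$ is CAT$(-\varepsilon)$ for some $\varepsilon>0$. It carries a proper action of
$$\widehat K=K/\langle\!\langle\pi,s_2s_1\rangle\!\rangle.$$

The cone on a slab is locally convex. Hence each of the hulls above, divided by its stabiliser in $K^\circ$ and coned off at its own cusps, maps to the coned manifold by a local isometry. Such a map lifts to an isometric embedding of universal covers \cite[II.4.14]{BH}. It follows that $\widehat K$ is hyperbolic, that the images of $L$, $A$ and the $A_j$ are quasiconvex, and that the $A_j$ inject. It also follows that parabolic points of $A$ with the same image in $X$ are $A$--equivalent.

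The chosen hyperplanes give convex separating subsets of $X$. A geodesic joining two limit points of $\widehat K$ leaves the coned horoballs, and so crosses one of them transversally. By \ref{special}(a), $\widehat K$ is virtually special.

{\em A finite quotient.} Suppose that $U^+=kU^-$ for some $k\in L$. Then $\infty$ and $k^{-1}\infty$ are parabolic points of $A$. They are not $A$--equivalent, since $L_\infty<A$ and $k\notin A$. So the image of $k$ in $\widehat K$ is not in the image of $A$. By separability there is a finite index $\dot K\lhd\widehat K$ such that this remains true in $\widehat K/\dot K$. We may also assume that $\dot K$ lies in the image of $K^\circ$, and that $\dot K\cap A_j<\dot A_j$.

Each cone point of $X$ is a tip of two layers, whose hulls meet there with an angle of $180^\circ$. Form a graph $\mathcal F$ with the layers of $X$ as vertices and the cone points as edges. The local isometry argument shows that $\mathcal F$ is a forest, and that the union of the hulls in one component is convex. So the stabiliser $J$ of a component is quasiconvex.

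The group $J$ is also almost malnormal. Suppose an axis lies in the unions belonging to two components. If it enters a coned copy of $B'$, both components contain that cone point. If not, it lifts to a geodesic in the hulls of two layers of $\Hn$, and by \ref{chambers}(4) these coincide or share a tip. In both cases the components are equal.

Take $\dot J<\dot K$ as in \ref{special}(b). The quotient of $J$ by the vertex stabilisers of $\dot J$ acts properly and cocompactly on a locally finite tree, so it is virtually free. Hence there is a finite index $J'\lhd J$ inside $\dot J$ whose quotient of the component is a simple graph. By \ref{special}(b) there is a finite quotient $Q$ of $\widehat K$ whose kernel lies in $\dot K$ and meets $J$ in $J'$. The quotient $\mathcal F_Q$ of $\mathcal F$ by this kernel is then simple. Let $A_j'$ be the kernel of $A_j\to Q$.

{\em A virtually free quotient.} Divide $K$ and $\widetilde T$ by the subgroup generated by those elements of $\ker(K\to Q)$ which fix a vertex. We obtain a group $G$ acting on a tree $T$. Its vertex stabilisers are the images in $Q$ of those of $K$. Finite subgroups of $K$ inject in $G$, and $\pi$ maps trivially.

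The image $\ell$ of $\widetilde\ell$ does not backtrack at a layer, by the choice of $\dot K$. It does not backtrack at a gap, because each edge of $\mathcal F_Q$ has distinct ends. So $\ell$ is a line and $E$ embeds in $G$. The cosets $gE$ for which $g\ell$ passes through a given layer correspond to the edges of $\mathcal F_Q$ at that layer. As $\mathcal F_Q$ has no multiple edges, two of these lines never continue to the same layer. So $E$ is the full stabiliser of $\ell$, and Lemma \ref{join} provides $\Omega$.
\end{proof}

\head{Proof of Theorems \ref{main} and \ref{orient}}
Take the frames of Proposition \ref{place} and the group $K$ of Proposition \ref{inner}. By separability we may shrink $\Gamma_2$ so that the stabiliser of each frame $yC_m$ lies in $yKy^{-1}$. Let $V$ be the open $\frac12$--neighbourhood of $C_m$. In $\Hn/\Gamma_2$, the neighbourhoods of the frames together form a cover of $V/K$, of degree $b_0$ say. Let $M_0$ be the complement of the frames in $\Hn/\Gamma_2$. It is relatively compact, and it meets these neighbourhoods in a degree $b_0$ cover of
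$$(V\setminus C_m)/K=\coprod_j\,(V\cap U_j)/A_j.$$

By Lemma \ref{outer}, Theorem \ref{special}(b) applies to each $\Gamma_Y$ and its edge groups. These edge groups are conjugate to finite index subgroups of the $A_j$. Choose finite index $\dot A_j\lhd A_j$ inside all the subgroups that the theorem provides, and let $A_j'$ be given by Proposition \ref{inner}. Each component of $M_0$ then has a finite regular cover in which every edge group becomes the corresponding $A_j'$.

Taking disjoint copies, we obtain such a cover of $M_0$ of constant degree $b_1$. In it, the part lying over $(V\cap U_j)/A_j$ is $(V\cap U_j)\times_{A_j}\Omega_j$, where $\Omega_j$ is a free $A_j/A_j'$--set of size $b_0b_1$.

Take $\Omega$ as in Proposition \ref{inner} with $b=b_0b_1$, and take $|\Omega|/b$ copies of the cover of $M_0$. For each $j$, the union of the copies of $\Omega_j$ is isomorphic to $\Omega$ as an $A_j$--set. These isomorphisms glue the copies isometrically to the manifold $V\times_K\Omega$ along $(V\setminus C_m)\times_K\Omega$.

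The result $W$ is a hyperbolic manifold without boundary. It is compact outside the horoball quotient $B\times_\Pi\Omega$, so it is complete and of finite volume. By \ref{inner}(3) this horoball quotient is a single cusp with cross-section $F_\alpha$. The manifold $W$ is connected, because $V\times_K\Omega$ is connected and meets every other piece.

Under the hypothesis of Theorem \ref{orient}, the group $\Pi$ preserves orientation. So do $K$, $\Gamma_2$ and the elements $y$, and hence $W$ is orientable. \qed

\head{Proof of Corollary \ref{groups}}
Apply Theorem \ref{orient} to $F\times S^1$, or to a torus, with $\alpha$ trivial and $\iota$ a reflection of a circle factor. The circle itself bounds a punctured torus. By \cite{AK}, every finite group acts freely on a flat torus $T$ with faithful linear part. The quotient of $T\times T$ by the diagonal action is orientable and has that group as its holonomy. \qed

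\head{Proof of Corollary \ref{odd}}
We may assume the manifold $M$ has dimension at least $2$. Let its holonomy have order $h$, and let $\chi\colon\pi_1M\to\Z$ be onto. The transfer to the translation lattice gives a central translation $z$ with $\chi(z)=h$. Choose a flat metric in which $z$ is orthogonal to the fibres of the affine map to the circle defined by $\chi$. Then $M$ is the mapping torus of an isometry whose order divides $h$. \qed

\head{Remarks}
(1) Since $|\Omega|$ can be taken arbitrarily large, each $F_\alpha$ is the cusp cross-section of infinitely many one--cusped manifolds. Their holonomy lies in the rational group $\G$, but by \cite{S} they are not arithmetic when $n\ge30$.

\medskip
(2) Propositions \ref{chambers} and \ref{place} make no essential use of the invariant direction $t$. It is needed for the layers, along which the cusps are joined one to another. This is the step that does not extend to flat manifolds whose holonomy preserves no line.

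\medskip
(3) The monodromy is adjusted only at the end of Lemma \ref{join}, using the reflections in $E$. For the third-turn manifold these reverse the orientation of $\Hn$, which is consistent with \cite{LR}.

\end{document}
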